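\documentclass[a4paper,12pt]{article}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Pk}{\mathcal P}
\newcommand{\D}{\mathcal D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Packing Measure for Self-Affine Sets and their Projections.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
\noindent We show that a strongly irreducible, proximal self-affine set in $\R^d$ which satisfies the strong open set condition and has affinity dimension $s<1$ has positive and finite $s$-dimensional packing measure, as does its projection onto every line.
\end{abstract}

\setlength{\parskip}{0.3cm} \setlength{\parindent}{0cm}

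\section{Introduction}

Once the dimension of a fractal is known, the next question is whether the set has positive and finite measure in that dimension. For self-similar sets with the open set condition the two questions were answered together, \cite{Hutchinson}. For self-affine sets the first question has been answered in great generality only recently. B\'ar\'any, Hochman and Rapaport proved that separated, strongly irreducible planar self-affine sets have the dimension predicted by Falconer, \cite{BHR, Falconer}. There are now versions of this theorem in higher dimensions, \cite{LPZ, Rapaport}, and for projections onto lines, \cite{BKK}.

Much less is known about the second question. Peres showed that Bedford-McMullen carpets with non-uniform fibres have infinite packing measure, \cite{Peres}. B\'ar\'any, K\"aenm\"aki and Yu studied dominated, irreducible, strongly separated planar sets of dimension $s<1$. They found that the Hausdorff measure is positive precisely when the set is Ahlfors regular, and that this amounts to an additional separation property of the projections, \cite{BKY}. So Hausdorff measure is sensitive to the way in which disjoint pieces of the set overlap after projection.

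Packing measure is known to tolerate overlaps better. Peres, Simon and Solomyak proved that it is positive for almost every member of a transversal family of self-similar sets of dimension less than one, \cite{PSS}, and there are analogous theorems for thin solenoids with a transversality property, \cite{MPR, RamsSimon}. However, Orponen showed that an individual self-similar set may have zero packing measure in its dimension, \cite{OrponenPacking}. As far as we know, it has remained open whether irreducibility and separation alone force a self-affine set of dimension less than one to have positive packing measure. The dimension theorems do not decide this, since they control the number of overlapping pieces only up to a subexponential factor.

In this article we show that the answer is yes, in every ambient dimension. Suppose that the linear parts are strongly irreducible and proximal, that the strong open set condition holds, and that the affinity dimension $s$ is less than one. Then the self-affine set has positive and finite $s$-dimensional packing measure. So does its orthogonal projection onto {\it every} line, with bounds which do not depend on the line. This is Theorem \ref{Main}. We assume no transversality and no domination, and there is no exceptional set of parameters. An example shows that the conclusion can fail for $1<s<2$. We do not settle the case $s=1$.

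The main step is Theorem \ref{Overlap}, which says that overlaps in the projections have exponentially small measure. Suppose that two small pieces of the set are far apart but overlap in projection. A slight turn of the direction slides one image across the other, while leaving their shapes almost unchanged. If the overlap survived many such turns, the images would have more additive structure than Shmerkin's inverse theorem \cite{Shmerkin} allows. Inverse theorems were combined with a comparison of nearby directions by Orponen and by Wu in their work on the Assouad dimension of projections, \cite{OrponenAssouad, Wu}.

\subsection{Packing Measure}

For $E\subset\R^d$ let $\Pk^s_0(E)$ be the limit as $\delta\to0$ of the supremum of $\sum_i(2r_i)^s$, taken over families of disjoint closed balls $B(x_i,r_i)$ with $x_i\in E$ and $r_i\leq\delta$. The packing measure of $E$ is
\[
\Pk^s(E):=\inf\Big\{\sum_j\Pk^s_0(E_j):E\subset\bigcup_jE_j\Big\}.
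\]
We use the following density theorem, see \cite[Theorem 6.11]{Mattila}.

\begin{lemma}\label{Density}
Let $\nu$ be a finite Borel measure, let $E$ be a Borel set, let $0<t<\infty$, and put $\Theta(x):=\liminf_{r\to0}(2r)^{-s}\nu(B(x,r))$. If $\Theta\leq t$ on $E$ then $\nu(E)\leq t\Pk^s(E)$. If $\Theta\geq t$ on $E$ then $\nu(E)\geq t\Pk^s(E)$.
\end{lemma}

\subsection{Notation}

Let $d\geq2$ and let $T_i(x)=A_ix+t_i$ be finitely many invertible affine maps of $\R^d$ with $\|A_i\|<1$. Their attractor is denoted by $K$, the space of infinite sequences of indices by $\Sigma$, the shift by $\sigma$ and the coding map by $\pi:\Sigma\to K$. For a word $w=w_1\cdots w_n$ we write $T_w:=T_{w_1}\circ\cdots\circ T_{w_n}$, $A_w:=A_{w_1}\cdots A_{w_n}$ and $K_w:=T_w(K)$. The corresponding cylinder is $[w]$, and $a|n$ denotes the first $n$ letters of $a\in\Sigma$. The two largest singular values of $A_w$ are $\alpha_1(w)\geq\alpha_2(w)$.

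A {\it direction} is a unit vector $\theta\in\R^d$. We let
\[
p_\theta(x):=\ip{\theta}{x},\qquad r_w(\theta):=|A_w^T\theta|,\qquad\theta_w:=\frac{A_w^T\theta}{r_w(\theta)}.
\]
Then
\begin{equation}\label{Pullback}
p_\theta(T_wx)=p_\theta(T_w0)+r_w(\theta)\,p_{\theta_w}(x),
\end{equation}
so a projection of $K_w$ is a scaled copy of another projection of $K$, as in \cite{FalKemp}.

Logarithms are to base $2$, and $\D_n$ is the partition of $\R$ into dyadic intervals of length $2^{-n}$. We write $x\lesssim y$ for $x\leq Cy$, and $x\asymp y$ for $x\lesssim y\lesssim x$. The constant $C$ may depend on the maps and on parameters which have been fixed, but never on a direction, a word or a scale.

\section{An Example of Dimension Larger than One}\label{ExampleSection}

We start with an example which shows how projections control the packing measure, and why we restrict the dimension. Nothing in this section is used later.

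Fix $0<\beta<\frac12<\lambda<1$ and consider the maps
\[
(x,y)\mapsto(\lambda x,\beta y),\qquad(x,y)\mapsto(\lambda x+1-\lambda,\beta y+1-\beta),
\]
whose attractors were studied by Przytycki and Urba\'nski, \cite{PrzUrb}. We fix a small closed arc $\mathcal C$ of directions centred at $e=(1,0)$, and then let $T_1,T_2$ be any sufficiently small affine perturbation of these maps.

The sets $K_1$ and $K_2$ are disjoint, and both matrices $A_i^T$ map $\mathcal C$ into its interior. We use some standard consequences of this cone condition, see for example \cite{BKY}. We have $r_w(\theta)\asymp\alpha_1(w)$ for $\theta\in\mathcal C$ and $\alpha_i(uv)\asymp\alpha_i(u)\alpha_i(v)$. The ratio $\alpha_2(w)/\alpha_1(w)$ tends to zero as $|w|\to\infty$. The affinity dimension $s\in(1,2)$ is close to the solution of $2\lambda\beta^{s-1}=1$, and there is an ergodic measure $m$ on $\Sigma$ with $m[w]\asymp\alpha_1(w)\alpha_2(w)^{s-1}$.

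{\bf Observation 1:} For $\theta\in\mathcal C$ the set $p_\theta(K)$ contains an interval of length $\gtrsim1$.

This is the usual covering argument for blenders, \cite{BonattiDiaz}. Fix $\delta>0$ with $1/(2\lambda)<1-2\delta$. Consider the lines which have a normal in $\mathcal C$ and cross the horizontal axis in $[\delta,1-\delta]$. If $\mathcal C$ and the perturbation are small, each of these lines is mapped to another by $T_1^{-1}$ or by $T_2^{-1}$, according to whether it crosses to the left or to the right of $\frac12$. Iterating, we see that each of them meets $K$.

{\bf Observation 2:} There is an $n_0$ with the following property. For every $n$ there is an $L$ such that, if $w$ ends with $1^L$, then $p_{e_w}(K_{1^{n+n_0}})$ and $p_{e_w}(K\setminus K_{1^n})$ are at distance $\gtrsim\alpha_1(1^n)$ from each other.

Let $\theta\in\mathcal C$ be the leading eigenvector of $A_1^T$, with eigenvalue $\lambda_1$, and let $x_1$ be the fixed point of $T_1$. The function $p_\theta(x-x_1)$ is positive on $K_2$, and so it is comparable to $\lambda_1^j$ on $K_{1^j2}$. This gives the statement for $\theta$, and $e_w$ is as close to $\theta$ as we wish when $L$ is large.

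{\bf Observation 3:} There is a $c>0$ such that, if $w$ ends with $1^L$ and is long enough in terms of $n$, then a ball of radius $2c\alpha_2(w)$ centred in $K_{w1^{n+n_0}}$ meets $K$ only in $K_{w1^n}$.

Since $K_1$ and $K_2$ are disjoint, the ball meets $K$ only in $K_w$ when $c$ is small. As in \cite{Kempton}, we pull it back by $T_w$ to a thin ellipse. By (\ref{Pullback}) the image of this ellipse under $p_{e_w}$ has length $\lesssim\alpha_2(w)/\alpha_1(w)$, and so Observation 2 applies.

\begin{theorem}\label{Example}
For these maps $\Pk^s(K)=\infty$.
\end{theorem}

\begin{proof}
Fix $n$, take $w$ as in Observation 3 and put $r=c\alpha_2(w)$. By Observation 1 there are $\gtrsim\alpha_1(w1^n)/r$ disjoint balls of radius $r$ centred in $K_{w1^{n+n_0}}$. The sum of $r^s$ over these balls is
\[
\gtrsim\alpha_1(w1^n)\alpha_2(w)^{s-1}\asymp\alpha_2(1^n)^{1-s}\,m[w1^n].
\]
Now cut each sequence at the end of the first occurrence of $1^{L+n}$ after some large time. This gives disjoint cylinders $[w1^n]$ of total measure one. Balls belonging to different cylinders are disjoint, by Observation 3 applied to the larger ball. Hence $\Pk_0^s(K)\gtrsim\alpha_2(1^n)^{1-s}$ for all $n$, and so $\Pk^s_0(K)=\infty$.

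By Baire's theorem, any countable cover of $K$ has a member whose closure contains some $K_v$. Since $K_v$ is a bi-Lipschitz image of $K$, and $\Pk^s_0$ is unchanged by taking closures, this member has infinite premeasure.
\end{proof}

These matrices are strongly irreducible and proximal, in the sense defined below, whenever they have no common eigenvector. Moreover $s$ can be taken close to any point of $(1,2)$. The argument rests on the factor $\alpha_2^{s-1}$, which makes the tips of the set very light. When $s<1$ there is no such factor and the packing measure is easily seen to be finite. The difficulty is then to show that it is not zero.

\section{Irreducible Systems and their Natural Measures}

From now on we make the following assumptions.

{\bf Irreducibility:} The matrices $A_i$ are {\it strongly irreducible}, meaning that they preserve no finite union of proper non-zero subspaces. They are also {\it proximal}, meaning that some limit of matrices $A_w/\|A_w\|$ has rank one. Both properties pass to the transposed matrices.

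{\bf Separation:} The {\it strong open set condition} holds. That is, there is an open set $U$ which meets $K$ and whose images $T_i(U)$ are disjoint subsets of $U$.

{\bf Dimension:} The affinity dimension is less than one. That is, there is an $s\in(0,1)$ for which $\big(\sum_{|w|=n}\|A_w\|^s\big)^{1/n}\to1$.

After a translation we may also assume that $0\in K$. We use the following measures, which were introduced by Guivarc'h and Le Page, \cite{GLP}.

\begin{lemma}\label{Measures}
There are probability measures $\PP_\theta$ on $\Sigma$, one for each direction, such that $\PP_{-\theta}=\PP_\theta$,
\[
\PP_\theta[w]\asymp r_w(\theta)^s\qquad\text{and}\qquad\PP_\theta[wv]=\PP_\theta[w]\,\PP_{\theta_w}[v].
\]
\end{lemma}

\begin{proof}
By the Schauder-Tychonoff theorem there are a probability measure $\omega$ on the unit sphere and a number $\lambda>0$ with
\[
\int\sum_i|A_iz|^s\varphi\Big(\frac{A_iz}{|A_iz|}\Big)\,d\omega(z)=\lambda\int\varphi\,d\omega
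\]
for all continuous $\varphi$. The support of $\omega$ is invariant, so it spans $\R^d$. Thus $\psi(v):=\int|\ip{v}{z}|^s\,d\omega(z)$ satisfies $\psi(v)\asymp|v|^s$ and $\sum_i\psi(A_i^Tv)=\lambda\psi(v)$. Summing over a basis gives $\sum_{|w|=n}\|A_w\|^s\asymp\lambda^n$, and hence $\lambda=1$. We set $\PP_\theta[w]:=\psi(A_w^T\theta)/\psi(\theta)$.
\end{proof}

We call the identity in Lemma \ref{Measures} the Markov property. Let $\PP$ be the average of the measures $\PP_\theta$ over an orthonormal basis. Then
\begin{equation}\label{Gibbs}
\PP_\theta[w]\lesssim\PP[w]\asymp\|A_w\|^s.
\end{equation}
In particular $\PP$ is comparable to the K\"aenm\"aki measure, see \cite{FengKaenmaki}. We put $\mu:=\PP\circ\pi^{-1}$. We can now state our main theorem.

\begin{theorem}\label{Main}
Under the three assumptions above, $0<\Pk^s(K)<\infty$, and there is a constant $C$ such that
\[
C^{-1}\leq\Pk^s(p_\theta(K))\leq C\qquad\text{for every direction }\theta.
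\]
Furthermore $\Pk^s|_K$ is equivalent to $\mu$, and $\Pk^s|_{p_\theta(K)}$ is equivalent to $\mu\circ p_\theta^{-1}$.
\end{theorem}

We need three facts about the matrix products. They belong to the theory developed in \cite{GLP, XGL}, and we prove them in the appendix in the form that we require.

\begin{prop}\label{Products}
There is a $\gamma\in(0,1)$ such that the following hold for all directions $\theta$ and $z$.
\begin{enumerate}
\item[(a)] $\PP_\theta$ is equivalent to $\PP$.
\item[(b)] $\PP\{a:\alpha_2(a|n)>2^{-\gamma n}\alpha_1(a|n)\}\lesssim2^{-\gamma n}$.
\item[(c)] $\PP_\theta\{a:|\ip{\theta_{a|n}}{z}|\leq r\}\lesssim r^\gamma$ for all $r\geq2^{-n}$.
\end{enumerate}
\end{prop}

Without a cone condition, a projection of $K_w$ can be much shorter than $K_w$ itself. To control this, for $M\geq1$ we let
\[
\Sigma(\theta,M):=\{a\in\Sigma:\|A_{a|n}\|\leq Mr_{a|n}(\theta)\text{ for all }n\}.
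\]

\begin{lemma}\label{Compare}
We have $\PP_\theta(\Sigma\setminus\Sigma(\theta,M))\lesssim M^{-s}$. If $|\theta-\theta'|\leq1/(2M)$, then $\frac12\leq r_w(\theta')/r_w(\theta)\leq\frac32$ for every prefix $w$ of an element of $\Sigma(\theta,M)$. In this case $\PP_\theta\asymp\PP_{\theta'}$ on $\Sigma(\theta,M)$, with constants independent of $M$.
\end{lemma}

\begin{proof}
The complement of $\Sigma(\theta,M)$ is a disjoint union of cylinders $[w]$ with $r_w(\theta)<\|A_w\|/M$, and these satisfy $\PP_\theta[w]\lesssim M^{-s}\PP[w]$. The second statement follows from $|r_w(\theta)-r_w(\theta')|\leq\|A_w\||\theta-\theta'|$. It shows that the two measures are comparable on all cylinders which meet the closed set $\Sigma(\theta,M)$, and the third statement follows.
\end{proof}

\section{The Projected Measures}

Let $\nu_\theta$ be the image of $\PP_\theta$ under $p_\theta\circ\pi$. For $0<r\leq1$ let $W(\theta,r)$ be the set of words $w$ which satisfy $r_w(\theta)\leq r$ and have no shorter prefix with this property. These words partition $\Sigma$, and they have $r_w(\theta)\asymp r$ and $\PP_\theta[w]\asymp r^s$. By (\ref{Pullback}) and the Markov property,
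\begin{equation}\label{Decomp}
\nu_\theta=\sum_{w\in W(\theta,r)}\PP_\theta[w]\,\nu_\theta^w,
\end{equation}
where $\nu_\theta^w$ is a translate of $\nu_{\theta_w}$ scaled by $r_w(\theta)$. In particular
\begin{equation}\label{Lower}
\nu_\theta(B(x,r))\gtrsim r^s\qquad\text{for all }x\in p_\theta(K).
\end{equation}

Let $H$ denote Shannon entropy. By (\ref{Decomp}) and the concavity of conditional entropy,
\begin{equation}\label{Entropy}
H(\nu_\theta,\D_{j+n})-H(\nu_\theta,\D_j)\geq\sum_{w\in W(\theta,2^{-j})}\PP_\theta[w]\,H(\nu_{\theta_w},\D_n)-O(1).
\end{equation}
So $\inf_\theta H(\nu_\theta,\D_n)$ is superadditive up to a constant, and the limit
\[
\kappa:=\lim_{n\to\infty}\frac1n\inf_\theta H(\nu_\theta,\D_n)
\]
exists. Since $W(\theta,r)$ has $O(r^{-s})$ elements, $0\leq\kappa\leq s<1$. In the next section we will see that $\kappa=s$.

We first show that balls of mass much larger than $r^\kappa$ are very rare. The argument is adapted from \cite{PeresSolomyak, ShmerkinSolomyak}.

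\begin{lemma}\label{Heavy}
For each $\epsilon>0$ there is a $c>0$ such that, for all $\theta$ and all $0<r\leq1$,
\[
\nu_\theta\{x:\nu_\theta(B(x,r))>r^{\kappa-\epsilon}\}\lesssim r^c.
\]
Consequently a union of $R$ intervals of length $r$ has $\nu_\theta$-measure $\lesssim Rr^{\kappa-\epsilon}+r^c$.
\end{lemma}

\begin{proof}
For $q\in(1,2]$ let $S(n):=\sup_\theta\sum_{I\in\D_n}\nu_\theta(I)^q$. In this proof the constants $C_i$ do not depend on $q$. For $r\asymp2^{-n}$, H\"older's inequality gives
\begin{equation}\label{Holder}
\int\nu_\theta(B(x,r))^{q-1}\,d\nu_\theta(x)\leq C_1^{q-1}S(n).
\end{equation}
We apply (\ref{Decomp}) with $r=2^{-n}$. For $J\in\D_{n+m}$ let $m_J$ be the sum of $\PP_\theta[w]$ over the words with $\nu^w_\theta(J)>0$. Jensen's inequality gives
\[
\nu_\theta(J)^q\leq m_J^{q-1}\sum_w\PP_\theta[w]\,\nu_\theta^w(J)^q.
\]
If $\nu_\theta^w(J)>0$, then $m_J\leq\nu_\theta(B(x,C_22^{-n}))$ for every $x$ in the support of $\nu^w_\theta$. Also $\sum_J\nu^w_\theta(J)^q\leq C_1^{q-1}S(m)$, by (\ref{Holder}) for $\theta_w$. Summing over $J$ and using (\ref{Holder}) again, we get
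\[
S(n+m)\leq C_3^{q-1}S(n)S(m).
\]

Choose $m$ such that $\inf_\theta H(\nu_\theta,\D_m)>(\kappa-\epsilon/2)m+\log C_3$. On probability vectors of a fixed length, $(q-1)^{-1}\log\sum_ip_i^q$ converges uniformly to $\sum_ip_i\log p_i$ as $q\to1$. So there is a $q>1$ with $C_3^{q-1}S(m)\leq2^{-(q-1)(\kappa-\epsilon/2)m}$. By submultiplicativity, the integral in (\ref{Holder}) is $\lesssim r^{(q-1)(\kappa-\epsilon/2)}$ for all $r\leq1$. Markov's inequality completes the proof.
\end{proof}

\subsection{Sliding One Measure across Another}

We use the following part of Shmerkin's inverse theorem, \cite[Theorem 2.1]{Shmerkin}, in the case $q=2$. For a finitely supported measure $\lambda$ we write $\|\lambda\|_2^2:=\sum_x\lambda(x)^2$.

\begin{theorem}[Shmerkin]\label{Inverse}
Given $\epsilon_0>0$ and $D_0\in\mathbb N$, there are $D\geq D_0$ and $\epsilon'>0$ such that the following holds for all large $\ell$. Let $m=\ell D$ and let $\lambda,\tau$ be probability measures on $2^{-m}\mathbb Z\cap[0,1)$ with $\|\lambda*\tau\|_2\geq2^{-\epsilon'm}\|\lambda\|_2$. Then, after translating $\lambda$ and $\tau$ by multiples of $2^{-m}$, there are subsets $X$ and $Y$ of their supports and integers $R_j,R_j'$, $0\leq j<\ell$, with these properties.
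\begin{enumerate}
\item $\|\lambda|_X\|_2\geq2^{-\epsilon_0m}\|\lambda\|_2$, and $\lambda(x)\leq2\lambda(x')$ for all $x,x'\in X$.
\item $\tau(Y)\geq2^{-\epsilon_0m}$.
\item Each interval of $\D_{jD}$ which meets $X$ contains exactly $R_j$ intervals of $\D_{(j+1)D}$ which meet $X$. The same holds for $Y$ and $R_j'$.
\item For each $j$, either $R_j'=1$ or $R_j\geq2^{(1-\epsilon_0)D}$.
\end{enumerate}
\end{theorem}

Two measures of dimension $\kappa$ have correlation at most about $\eta^\kappa$ at scale $\eta$. The next proposition says that a random translation improves this by a power of $\eta$. This is where we use the assumption $s<1$.

\begin{prop}\label{Slide}
For each $\beta\in(0,1)$ there is a $\delta>0$ such that the following holds for every $C\geq1$ and all $\eta$ small enough in terms of $C$. Let $\theta$ be a direction, and let $\nu',\nu'',\tau$ be measures of mass at most one on $[-C,C]$ with $\nu'\leq\nu_\theta$. Suppose that every interval $I$ of length $\eta$ satisfies
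\[
\nu'(I)\leq\eta^{\kappa-\delta},\qquad\nu''(I)\leq\eta^{\kappa-\delta},\qquad\tau(I)\leq\eta^\beta.
\]
Then
\[
(\nu'\times\nu''\times\tau)\{(x,y,t):|x+t-y|\leq C\eta\}\leq\eta^{\kappa+\delta}.
\]
\end{prop}

\begin{proof}
Let $\epsilon_1:=\beta(1-\kappa)/8$. By Lemma \ref{Heavy} there is a $c_1>0$ such that, for all $\theta$ and $D$, a union of $O(2^{(\kappa-2\epsilon_1)D})$ intervals of length $2^{-D}$ has $\nu_\theta$-measure $\lesssim2^{-2c_1D}$. We choose $D_0$ large and $\epsilon_0$ small in terms of $\epsilon_1$ and $c_1$. We then take $D$ and $\epsilon'$ from Theorem \ref{Inverse}, and choose $\delta$ much smaller than $\epsilon_0$ and $\epsilon'$.

Suppose that the conclusion fails. At the cost of a constant factor we may restrict $\nu'$ and $\tau$ to intervals of length $\frac14$. Choose $m=\ell D$ with $2^{-m}\asymp\eta$, and move the mass of each interval of $\D_m$ to its left endpoint. By the Cauchy-Schwarz inequality,
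\[
\|\nu'*\tau\|_2\|\nu''\|_2\gtrsim\eta^{\kappa+\delta},\qquad\text{while}\qquad\|\nu'\|_2^2,\ \|\nu''\|_2^2\lesssim\eta^{\kappa-\delta}.
\]
It follows that $\|\nu'*\tau\|_2\gtrsim\eta^{2\delta}\|\nu'\|_2$, that $\tau$ has mass $\gtrsim\eta^{2\delta}$, and that $\|\nu'\|_2^2\gtrsim\eta^{\kappa+3\delta}$. So Theorem \ref{Inverse} applies to translates of the normalisations of $\nu'$ and $\tau$. We translate the resulting sets $X$ and $Y$ back to their original positions.

By the first property, $\nu'$ is constant on $X$ up to a factor of two and $\|\nu'|_X\|_2^2\gtrsim\eta^{\kappa+3\delta+2\epsilon_0}$. Therefore
\begin{equation}\label{SizeX}
|X|\leq2^{(\kappa+3\epsilon_0)m}\qquad\text{and}\qquad\nu_\theta(X^+)\geq2^{-3\epsilon_0m},
\end{equation}
where $X^+:=X+[0,2^{-m})$. The second property gives $|Y|\geq2^{\beta m/2}$. So $R_j'>1$, and hence $R_j\geq2^{(1-\epsilon_0)D}$, for at least $\beta\ell/2$ values of $j$.

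Call $j$ {\it thin} if $R_j\leq2^{(\kappa-2\epsilon_1)D}$. Let $E_j$ be the union of the cylinders $[w]$, $w\in W(\theta,2^{-jD})$, for which $p_\theta(K_w)$ meets $X^+$. These sets decrease with $j$. For such a word $w$, the image of $E_{j+1}\cap[w]$ under $p_\theta\circ\pi$ is covered by $O(R_j)$ intervals of length $2^{-(j+1)D}$. If $j$ is thin, then after rescaling by $r_w(\theta)$ our choices of $c_1$ and $D_0$ give $\PP_\theta(E_{j+1}\cap[w])\leq2^{-c_1D}\PP_\theta[w]$. Since $\nu_\theta(X^+)\leq\PP_\theta(E_\ell)$, it follows from (\ref{SizeX}) that at most $3\epsilon_0\ell/c_1$ values of $j$ are thin. Thus
\[
\frac{\log|X|}{m}=\frac1\ell\sum_{j<\ell}\frac{\log R_j}{D}\geq\kappa+\frac{\beta(1-\kappa)}{2}-2\epsilon_1-\epsilon_0-\frac{3\epsilon_0}{c_1}.
\]
For small $\epsilon_0$ this contradicts (\ref{SizeX}).
\end{proof}

\section{Turning the Direction of Projection}

Given $c>0$, we say that a direction $\theta$ is {\it $m$-good} if there is a Borel set $G\subset\Sigma$ such that $\PP_\theta(G)\geq1-2^{-cm}$ and
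\begin{equation}\label{Good}
(\PP_\theta\times\PP_\theta)\{(a,b)\in G^2:a_1\neq b_1,\ |p_\theta(\pi a-\pi b)|\leq2^{-m}\}\leq2^{-(\kappa+c)m}.
\end{equation}
A particular direction need not be good, since two pieces of $K$ may have exactly the same projection. However, the directions which we meet on zooming in are good with high probability, wherever we start.

\begin{prop}\label{Turn}
There is a $c>0$ such that, for all large $m$, all $N\geq m$ and every direction $\zeta$,
\[
\PP_\zeta\{a:\zeta_{a|N}\text{ is not $m$-good}\}\leq2^{-cm}.
\]
\end{prop}

\begin{proof}
Choose $L\geq1$ such that $\|A_i^{-1}\|\leq2^L$ for all $i$. Put
\[
k:=\lfloor m/(L+4)\rfloor,\qquad\eta:=2^{-\gamma k/2}.
\]
Let $\delta\leq1$ be given by Proposition \ref{Slide} with $\beta=\gamma/2$, and let $\epsilon:=\gamma\delta/20$. We call a quantity {\it negligible} if it is $\lesssim2^{-c'k}$ for some fixed $c'>0$.

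{\it Step 1: the last $k$ letters almost determine the direction.} Write a word of length $N$ as $w'w$ with $|w|=k$, and put $\theta':=\zeta_{w'}$ and $\theta:=\zeta_{w'w}$. By Proposition \ref{Products}(b), (\ref{Gibbs}) and Lemma \ref{Compare}, we may discard words of negligible total probability and assume that
\[
\alpha_2(w)\leq2^{-\gamma k}\alpha_1(w),\qquad r_w(\theta')\geq2^{-\epsilon k}\alpha_1(w).
\]
Choose unit vectors $g,g'$ with $A_wg=\alpha_1(w)g'$, and define the linear map
\[
Qz:=\frac{A_wz}{\alpha_1(w)}-\ip{g}{z}g'.
\]
Note that $g$, $g'$ and $Q$ depend only on $w$. The range of $Q$ is orthogonal to $g'$ and $\|Q\|\leq2^{-\gamma k}$. Also $|Qz|\geq2^{-Lk}|z^\perp|$, where $z^\perp$ is the component of $z$ orthogonal to $g$. We have $|\ip{\theta'}{g'}|\gtrsim2^{-\epsilon k}$, and so
\begin{equation}\label{Xi}
\theta=\pm\frac{g+\xi}{|g+\xi|},\qquad\text{where }\ \xi:=\frac{Q^T\theta'}{\ip{\theta'}{g'}}\ \text{ and }\ |\xi|\lesssim2^{(\epsilon-\gamma)k}.
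\end{equation}

{\it Step 2: the set $G$.} Let $\mathcal R$ be the set of powers of two between $2^{-(L+1)k-2}$ and $2^{-\gamma k}\operatorname{diam}K$. It has $O(k)$ elements. Given $a\in\Sigma$ and $\rho\in\mathcal R$, let $u$ and $u^+$ be the prefixes of $a$ in $W(g,\rho)$ and $W(g,\rho\eta)$ respectively. Fix a large constant $C_1$, and let $G$ be the set of $a$ which satisfy the following for all $\rho\in\mathcal R$.
\begin{enumerate}
\item[(i)] $a\in\Sigma(g,2^{\epsilon k})$.
\item[(ii)] $\operatorname{dist}(\pi a,K_i)\geq2^{-k}$ for all $i\neq a_1$.
\item[(iii)] $\nu_g(B(p_g(\pi a),2^{2\epsilon k}\rho))\leq2^{3\epsilon k}\rho^\kappa$.
\item[(iv)] $\nu_g^u(B(p_g(\pi a),C_1\rho\eta))\leq2^{\epsilon k}\eta^\kappa$.
\item[(v)] $\nu_\theta^{u^+}(B(p_\theta(\pi a),2^{1-m}))\leq2^{\epsilon k}\big(2^{-m}/(\rho\eta)\big)^\kappa$.
\end{enumerate}
Let $G'\supset G$ be the set defined by (i)--(iv) alone. It depends only on $w$.

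We claim that $\PP_\theta(\Sigma\setminus G)$ is negligible. By (\ref{Xi}) and Lemma \ref{Compare}, the set in (i) contains $\Sigma(\theta,2^{\epsilon k-1})$, whose complement is negligible. On the set in (i) we have $\PP_\theta\asymp\PP_g$ and $r_{u^+}(\theta)\asymp\rho\eta$.

For (ii), choose a word $w_0$ with $K_{w_0}\subset U$. If $w_0$ occurs in $a$ directly after the $n$th letter, where $n\geq1$, then $T_{a_1}(U)$ contains a ball of radius $\gtrsim2^{-Ln}$ about $\pi a$. This ball misses $K_i\subset T_i(\overline U)$ for $i\neq a_1$. The conditional probability of each letter is bounded below, so the probability that $w_0$ fails to occur in this way with $n\leq k/(2L)$ is negligible.

After rescaling, (iii), (iv) and (v) concern balls with radii between $2^{-2m}$ and $2^{-\gamma k/4}$. As $k\asymp m$, Lemma \ref{Heavy} shows that each fails with negligible probability. This proves the claim.

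{\it Step 3: reduction to pairs of cylinders.} Let $(a,b)$ be a pair counted in (\ref{Good}), and put $z:=\pi a-\pi b$. By (ii) we have $|z|\geq2^{-k}$, and then (\ref{Xi}) gives $|z^\perp|\geq|z|/2$. Hence $\rho\leq|Qz|<2\rho$ for some $\rho\in\mathcal R$. We fix $\rho$ and estimate the measure of the corresponding pairs.

Let $u,v\in W(g,\rho)$ be the prefixes of $a$ and $b$, and put $z_{uv}:=T_u0-T_v0$. By (i) we have $\|A_u\|,\|A_v\|\leq2^{\epsilon k}\rho$, so $|Q(z-z_{uv})|\lesssim2^{(\epsilon-\gamma)k}\rho$. Also $|\ip{g}{z}|\leq|\ip{\xi}{z}|+O(2^{-m})\lesssim2^{\epsilon k}\rho$. Thus
\begin{equation}\label{Pairs}
\rho/2\leq|Qz_{uv}|\leq3\rho\qquad\text{and}\qquad|p_g(z_{uv})|\lesssim2^{\epsilon k}\rho.
\end{equation}
Let $\mathcal V$ be the set of all pairs $u,v\in W(g,\rho)$ which satisfy (\ref{Pairs}) and whose cylinders both meet $G'$. The important point is that $\mathcal V$ does not depend on $w'$. For fixed $u$, all of the sets $p_g(K_v)$ with $(u,v)\in\mathcal V$ lie in one ball of the kind in (iii). Therefore
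\begin{equation}\label{MassV}
\sum_{(u,v)\in\mathcal V}\PP_g[u]\,\PP_g[v]\leq2^{3\epsilon k}\rho^\kappa.
\end{equation}

Next fix $a$ and the prefix $v^+\in W(g,\rho\eta)$ of $b$. By (v), the possible $b$ occupy a proportion at most $2^{\epsilon k}(2^{-m}/(\rho\eta))^\kappa$ of the $\PP_\theta$-measure of $[v^+]$. We record this factor, and from now on allow $b$ to be any element of $[v^+]$. We may also replace $\PP_\theta$ by $\PP_g$, by (i).

Let $\nu'_u$ be the restriction of $\nu_{g_u}$ to the set of $x$ with $\nu_{g_u}(B(x,\eta))\leq2^{\epsilon k}\eta^\kappa$, and define $\nu_v'$ in the same way. By (iv), if $C_1$ is large enough, the points
\[
x:=p_{g_u}(\pi\sigma^{|u|}a),\qquad y:=p_{g_v}(\pi\sigma^{|v|}b)
\]
lie in these two sets. Since $|\xi|(\|A_u\|+\|A_v\|)\lesssim\rho\eta$, we have
\[
\ip{g+\xi}{\pi a-\pi b}=\ip{g+\xi}{z_{uv}}+r_u(g)x-r_v(g)y+O(\rho\eta),
\]
and the left hand side is $O(\rho\eta)$. Put
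\[
t_{uv}(\theta'):=\frac{\ip{g+\xi}{z_{uv}}}{r_u(g)}=\frac{p_g(z_{uv})}{r_u(g)}+\frac{\ip{\theta'}{h}}{\ip{\theta'}{g'}},\qquad\text{where }h:=\frac{Qz_{uv}}{r_u(g)}.
\]
We have shown that the contribution of $\rho$ to the left hand side of (\ref{Good}) is
\begin{equation}\label{Contribution}
\lesssim2^{\epsilon k}\Big(\frac{2^{-m}}{\rho\eta}\Big)^\kappa\sum_{(u,v)\in\mathcal V}\PP_g[u]\,\PP_g[v]\,\Phi_{uv}(t_{uv}(\theta')),
\end{equation}
where, for a constant $C_2$,
\[
\Phi_{uv}(t):=(\nu'_u\times\nu'_v)\Big\{(x,y):\Big|x+t-\frac{r_v(g)}{r_u(g)}y\Big|\leq C_2\eta\Big\}.
\]

{\it Step 4: averaging over $w'$.} Fix $w$ and $(u,v)\in\mathcal V$. Give each word $w'$ for which $w'w$ was not discarded the weight $\PP_\zeta[w']$, and let $\tau$ be the resulting distribution of $t_{uv}(\zeta_{w'})$. The function $\Phi_{uv}$ vanishes outside a bounded interval, and we restrict $\tau$ to that interval.

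The vector $h$ is orthogonal to $g'$, and $|h|\geq\frac12$ by (\ref{Pairs}). If $t_{uv}(\theta')$ lies in a given interval of length $\eta$, then $|\ip{\theta'}{h-t_0g'}|\leq\eta$ for a number $t_0$ determined by the interval. Here $|h-t_0g'|\geq\frac12$ and $|w'|\geq k$. So by Proposition \ref{Products}(c) the interval has $\tau$-measure $\lesssim\eta^\gamma$.

Now $2^{\epsilon k}=\eta^{-\delta/10}$ and $r_u(g)\asymp r_v(g)$. Hence Proposition \ref{Slide} applies with $\nu'=\nu'_u$ and with $\nu''$ a scaled copy of $\nu'_v$, and it gives $\int\Phi_{uv}\,d\tau\leq\eta^{\kappa+\delta}$.

Finally $\PP_\zeta[w'w]\lesssim\PP_\zeta[w']\,\PP[w]$ by (\ref{Gibbs}). We sum (\ref{Contribution}) over $w'$, then use (\ref{MassV}), and then sum over $\rho$ and $w$. The integral of the left hand side of (\ref{Good}) over the words that were not discarded is
\[
\lesssim k\,2^{4\epsilon k}\eta^\delta\,2^{-\kappa m}=k\,2^{-6\epsilon k}\,2^{-\kappa m}.
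\]
As $k\asymp m$, the proposition follows from Markov's inequality if $c$ is small enough.
\end{proof}

We use Proposition \ref{Turn} twice. The first application identifies $\kappa$.

\begin{cor}\label{Kappa}
We have $\kappa=s$.
\end{cor}

\begin{proof}
Fix $\epsilon\in(0,1)$ and put $\kappa':=\min\{(1-\epsilon)s,\kappa+c\}$. It is enough to show that $\kappa\geq\kappa'$. For each $m$-good direction $\theta$ we choose a set $G(\theta,m)$ as in the definition.

Let $n$ be large. Given $\theta$, write $m(w):=\lfloor n+\log r_w(\theta)\rfloor$. Let $Z(\theta)$ be the set of $a$ with the following property: for every prefix $w$ of $a$ with $r_w(\theta)\geq2^{-(1-\epsilon)n}$, the direction $\theta_w$ is $m(w)$-good and $\sigma^{|w|}a\in G(\theta_w,m(w))$.

We sort the pairs $(a,b)\in Z(\theta)^2$ with $|p_\theta(\pi a-\pi b)|\leq2^{-n}$ by their longest common prefix $w$. The sum of $\PP_\theta[w]^2$ over words with $2^{-j-1}<r_w(\theta)\leq2^{-j}$ is $\lesssim2^{-sj}$. So by (\ref{Good}) these pairs have measure
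\[
\lesssim2^{-(1-\epsilon)sn}+\sum_{0\leq j\leq n}2^{-sj}2^{-(\kappa+c)(n-j)}\lesssim n2^{-\kappa'n}.
\]
Entropy is concave, and the entropy of a probability vector $(p_i)$ is at least $-\log\sum p_i^2$. Hence
\begin{equation}\label{EntropyZ}
H(\nu_\theta,\D_n)\geq\PP_\theta(Z(\theta))\,\kappa'n-O(\log n).
\end{equation}

Now let $\zeta$ be any direction and let $j\geq Cn$, where $C$ is a large constant. Choose $a$ according to $\PP_\zeta$, and let $v$ be its prefix in $W(\zeta,2^{-j})$. We condition on the shorter prefix of $a$ in $W(\zeta,2^{Cn-j})$. The event $\sigma^{|v|}a\notin Z(\zeta_v)$ involves only prefixes which are longer than this one by between $n$ and $O(n)$ letters, and values of $m$ between $\epsilon n-1$ and $n$. By Proposition \ref{Turn} and the Markov property, its probability is $\lesssim n^22^{-c\epsilon n}$.

So (\ref{Entropy}) and (\ref{EntropyZ}) give $H(\nu_\zeta,\D_{j+n})-H(\nu_\zeta,\D_j)\geq(\kappa'-o(1))n$ as $n\to\infty$, uniformly over $\zeta$ and $j\geq Cn$. Summing over multiples $j$ of $n$ shows that $\kappa\geq\kappa'$.
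\end{proof}

The second application passes from measures to sets. We call a pair $(\theta,a)$ {\it $m$-ambiguous} if there is some $b\in\Sigma$ with $b_1\neq a_1$ and $|p_\theta(\pi a-\pi b)|\leq2^{-m}$.

\begin{theorem}\label{Overlap}
There is a $c_*>0$ such that, for all $N\geq m$ and every direction $\zeta$,
\[
\PP_\zeta\{a:(\zeta_{a|N},\sigma^Na)\text{ is $m$-ambiguous}\}\lesssim2^{-c_*m}.
\]
\end{theorem}

\begin{proof}
We may assume that $m$ is large. By Proposition \ref{Turn} and the Markov property, it is enough to bound $\PP_\theta\{a:(\theta,a)\text{ is $m$-ambiguous}\}$ when $\theta$ is $(m-3)$-good. Let $G$ be the corresponding set.

Suppose that $I\in\D_m$ contains $p_\theta(\pi a)$ for some such $a$. The concentric interval $5I$ then contains the images of two cylinders which have different first letters and have $\PP_\theta$-measure $\gtrsim2^{-sm}$. Each point lies in a bounded number of the intervals $5I$.

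There are $\lesssim2^{(s-c)m}$ intervals $I$ for which one of the two cylinders has at least half of its measure outside $G$. Each of the other intervals contributes $\gtrsim2^{-2sm}$ to the left hand side of (\ref{Good}) at level $m-3$. Since $\kappa=s$, there are $\lesssim2^{(s-c)m}$ of these too. By Lemma \ref{Heavy} with $\epsilon=c/2$, the union of all these intervals has exponentially small $\nu_\theta$-measure.
\end{proof}

\section{Positivity of Packing Measure}

The estimate of Theorem \ref{Overlap} is summable, and so we can exclude overlaps at all but a bounded number of levels at once. It costs little to allow non-linear maps here.

\begin{prop}\label{Bounded}
Let $\theta$ be a direction and let $M\geq1$. Let $f$ be a real function defined near the convex hull of $K$, whose gradient is H\"older continuous and satisfies $|\nabla f-\theta|\leq1/(4M)$ on that hull. Then for each $\delta>0$ there are a constant $C$ and a Borel set $\Omega\subset\Sigma$ with $\PP_\theta(\Omega)\geq\PP_\theta(\Sigma(\theta,M))-\delta$ such that
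\[
\PP_\theta\{a\in\Omega:f(\pi a)\in E\}\leq C\,\Pk^s(E)
\]
for all Borel sets $E\subset\R$. Apart from the maps $T_i$, the constant $C$ depends only on $M$, $\delta$ and the H\"older exponent and constant of $\nabla f$.
\end{prop}

\begin{proof}
Let $\alpha$ be the H\"older exponent, and choose $c_0\in(0,\frac12)$ such that $\|A_i\|^{\alpha/2}\leq2^{-2c_0}$ for all $i$.

For $m\leq k$ let $E(k,m)$ be the set of $a\in\Sigma(\theta,M)$ for which $(\zeta_{a|k},\sigma^ka)$ is $m$-ambiguous, where $\zeta$ is the direction of $\nabla f(T_{a|k-m}0)$. The direction $\zeta$ is constant on each cylinder $[w]$ of length $k-m$, and $|\zeta-\theta|\leq1/(2M)$. So Lemma \ref{Compare}, followed by Theorem \ref{Overlap} for the direction $\zeta_w$, gives
\begin{equation}\label{Conditional}
\PP_\theta(E(k,m)\cap[w])\lesssim2^{-c_*m}\,\PP_\theta[w].
\end{equation}

Let $k_0$ and $l_0$ be large constants, and let $n$ be much larger. For $a\in\Sigma(\theta,M)$ put
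\[
l_k:=n+\log r_{a|k}(\theta),\qquad m_k:=\lfloor\min\{l_k/2,c_0k\}\rfloor.
\]
Suppose that $|f(\pi a)-f(\pi b)|\leq2^{-n}$, and that the longest common prefix of $a$ and $b$ has length $k$, where $k\geq k_0$ and $l_k\geq l_0$. We linearise $f$ at $T_{a|k-m_k}0$ and use (\ref{Pullback}). Since $r_{a|k}(\zeta)\geq r_{a|k}(\theta)/2\geq\|A_{a|k}\|/(2M)$, we obtain
\[
|p_{\zeta_{a|k}}(\pi\sigma^ka-\pi\sigma^kb)|\lesssim2^{-l_k}+\|A_{a|k-m_k}\|^\alpha\lesssim2^{-2m_k}.
\]
If $k_0$ and $l_0$ are large enough, it follows that $a\in E(k,m_k)$.

We now bound the measure of the set of $a$ for which this happens for some $k$. By (\ref{Conditional}), the cases with $m_k=\lfloor c_0k\rfloor$ contribute $\lesssim\sum_{k\geq k_0}2^{-c_*c_0k}$. In the other cases $m:=m_k$ equals $\lfloor l_k/2\rfloor$, and so $0\leq l_{k-m}\leq C_1m$ for a constant $C_1$. This last condition depends only on $a|k-m$, and for given $a$ and $m$ it holds for $O(m)$ values of $k$. By (\ref{Conditional}) again, these cases contribute $\lesssim\sum_{m\geq l_0/2-1}m2^{-c_*m}$. We choose $k_0$ and $l_0$, independently of $n$, so that the total is at most $\delta$.

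Let $a$ be one of the remaining points of $\Sigma(\theta,M)$. Every $b\in[a|k_0]$ with $|f(\pi a)-f(\pi b)|\leq2^{-n}$ must then agree with $a$ up to the first $k$ for which $l_k<l_0$. Writing $\lambda_w$ for the image of $\PP_\theta|_{[w]}$ under $f\circ\pi$, we conclude that
\begin{equation}\label{BoundedDensity}
\lambda_{a|k_0}(B(f(\pi a),2^{-n}))\leq C_22^{-sn}.
\end{equation}

Let $\Omega$ be the set of $a$ which satisfy (\ref{BoundedDensity}) for infinitely many $n$. By Fatou's lemma $\PP_\theta(\Omega)\geq\PP_\theta(\Sigma(\theta,M))-\delta$. For $a\in\Omega$ the lower density of $\lambda_{a|k_0}$ at $f(\pi a)$ is at most $C_2$. The result follows on applying Lemma \ref{Density} to each of the finitely many measures $\lambda_w$ with $|w|=k_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Every ball $B(x,r)$ with $x\in K$ and $r\leq1$ contains a set $K_w$ with $\|A_w\|\gtrsim r$. So $\mu(B(x,r))\gtrsim r^s$ by (\ref{Gibbs}). Together with (\ref{Lower}) and Lemma \ref{Density}, this gives
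\[
\Pk^s|_K\lesssim\mu\qquad\text{and}\qquad\Pk^s|_{p_\theta(K)}\lesssim\nu_\theta,
\]
which proves the upper bounds.

For the lower bounds we apply Proposition \ref{Bounded} to $f=p_\theta$, for which any $M$ is allowed. Take $\delta=\frac14$, and use Lemma \ref{Compare} to choose $M$ with $\PP_\theta(\Sigma(\theta,M))\geq\frac34$ for all $\theta$. Then $\Pk^s(p_\theta(K))\geq1/(2C)$, where $C$ does not depend on $\theta$.

Letting $M\to\infty$ and $\delta\to0$ shows that $\nu_\theta\ll\Pk^s$. So $\Pk^s|_{p_\theta(K)}$ is equivalent to $\nu_\theta$, which is equivalent to $\mu\circ p_\theta^{-1}$ by Proposition \ref{Products}(a). Finally, an orthogonal projection does not increase packing measure. Thus $\Pk^s(E)=0$ implies $\Pk^s(p_\theta(E))=0$, and hence $\mu(E)=0$. So $\mu\ll\Pk^s|_K$, and in particular $\Pk^s(K)>0$.
\end{proof}

The non-linear case has the following consequence for distance sets.

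\begin{cor}
For all $y\in\R^d$ outside a single affine hyperplane, the pinned distance set $\{|x-y|:x\in K\}$ has positive and finite $s$-dimensional packing measure.
\end{cor}

\begin{proof}
The measure is finite because the set is a Lipschitz image of $K$. By Lemma \ref{RankOne} below, we can fix $a\in\Sigma$ and a unit vector $F$ such that $|A_{a|n}^Tv|/\|A_{a|n}\|\to|\ip{v}{F}|$ for all $v$. Suppose that $\ip{\pi a-y}{F}\neq0$, and let $\theta$ be the direction of $\pi a-y$. On the convex hull of $K$, the gradient of
\[
f_n(x):=\frac{|T_{a|n}x-y|}{r_{a|n}(\theta)}
\]
differs from $\theta_{a|n}$ by an amount which tends to zero uniformly. So for large $n$ Proposition \ref{Bounded} gives $\Pk^s(f_n(K))>0$, and $f_n(K)$ is a scaled copy of part of the pinned distance set.
\end{proof}

\section{Final Remarks and Questions}

Some irreducibility is needed in Theorem \ref{Main}. A Bedford-McMullen carpet which is not contained in a vertical line, has affinity dimension $s<1$ and has two rectangles in one column has a projection of dimension less than $s$. In the plane, a strongly irreducible system which is not proximal consists of similarities for some inner product. So for $d=2$ the conclusion $0<\Pk^s(K)<\infty$ holds without proximality, by the classical theory. Our argument for the projections does use it.

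We finish with three questions.

{\bf Question 1:} What happens when $s=1$? Our proof that $\Pk^s(K)$ is finite still applies, but that of Proposition \ref{Slide} does not. Is $\Pk^1(K)=0$ whenever the sets $K_i$ are disjoint?

{\bf Question 2:} Is $\Pk^s(K)$ infinite for every separated, strongly irreducible, proximal planar system with $1<s<2$? Section \ref{ExampleSection} uses a tip of $K$ which belongs to only one piece, and the situation is unclear when several pieces share a supporting line.

{\bf Question 3:} The strong open set condition was used only for condition (ii) in the proof of Proposition \ref{Turn}. Can it be replaced by exponential separation?

\section{Appendix: Products of the Matrices}

Here we prove Proposition \ref{Products}. The first two lemmas follow the martingale method of Furstenberg, as adapted to these measures in \cite{GLP}.

\begin{lemma}\label{RankOne}
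For $\PP$-almost every $a$ we have $\alpha_2(a|n)/\alpha_1(a|n)\to0$, and there is a unit vector $F(a)$, unique up to sign, such that
\[
\frac{|A_{a|n}^Tv|}{\|A_{a|n}\|}\to|\ip{v}{F(a)}|
\]
uniformly over unit vectors $v$.
\end{lemma}

\begin{proof}
Let $\psi$ be the function from the proof of Lemma \ref{Measures}, and put $M_u(v):=\psi(A_u^Tv)/\PP[u]$. For each $v$ the sequence $M_{a|n}(v)$ is a bounded martingale under $\PP$. So it converges almost surely, and $\sum_n\int|M_{a|n+k}(v)-M_{a|n}(v)|^2\,d\PP$ is finite for each $k$. For a fixed word $w$ we have $\PP[uw]\asymp\PP[u]$, and it follows that $M_{(a|n)w}(v)$ almost surely has the same limit. By equicontinuity, for almost every $a$ this holds for all $v$ and $w$ at once. We call the limit $M(v)$.

Let $B$ be any limit point of $A_{a|n}^T/\|A_{a|n}\|$. Then $\psi(Bv)$ and all of the functions $\psi(A_w^TBv)$ are positive multiples of $M(v)$. Let $R$ be a rank one limit of matrices $A_w^T/\|A_w\|$, and use irreducibility to choose $u$ with $RA_u^TB\neq0$. The function $\psi(RA_u^TBv)$ is a non-zero multiple of $M(v)$, and its zero set is a hyperplane. Hence $B$ has rank one, and its kernel $\{M=0\}$ does not depend on the limit point. We take $F(a)$ to be a normal to this kernel.
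\end{proof}

The formula in the lemma shows that $F(ia)$ is parallel to $A_iF(a)$, and that
\begin{equation}\label{RN}
\frac{d\PP_\theta}{d\PP}(a)=\lim_{n\to\infty}\frac{\PP_\theta[a|n]}{\PP[a|n]}\asymp|\ip{\theta}{F(a)}|^s.
\end{equation}

\begin{lemma}\label{Proper}
For every linear hyperplane $V$ we have $\PP\{F\in V\}=0$.
\end{lemma}

\begin{proof}
Suppose not. By L\'evy's zero-one law there are cylinders $[w]$ on which the event $F\in V$ has conditional probability arbitrarily close to one. Conditioned on $[w]$, the law of $\sigma^{|w|}a$ is a convex combination of measures $\PP_\theta$. So there are directions $\theta_n$ and hyperplanes $V_n$ with $\PP_{\theta_n}\{F\in V_n\}\to1$. We pass to a subsequence along which $\theta_n\to\theta$ and $V_n\to V'$. By (\ref{RN}),
\[
\int\operatorname{dist}(F,V')\,|\ip{\theta}{F}|^s\,d\PP=0.
\]
Thus the support of the law of the line $\R F$ lies in $V'\cup\theta^\perp$. Each $A_i$ maps this support into itself, because $\PP[iw]\asymp\PP[w]$. The smallest finite union of subspaces which contains the support is then invariant, and this contradicts strong irreducibility.
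\end{proof}

\begin{proof}[Proof of Proposition \ref{Products}]
Part (a) follows from (\ref{RN}) and Lemma \ref{Proper}.

The sum $\sum_{|w|=n}(\alpha_1(w)\alpha_2(w))^{s/2}$ is submultiplicative in $n$. It is comparable to $\int(\alpha_2(a|n)/\alpha_1(a|n))^{s/2}\,d\PP$, which tends to zero by Lemma \ref{RankOne}. So it decays exponentially, and (b) follows from Markov's inequality.

For (c), we apply Lemmas \ref{RankOne} and \ref{Proper} to the transposed matrices, reading words in reverse order. Together with the compactness of the sphere and (\ref{Gibbs}), they show that
\[
\sup_{|z|=1}\PP\{a:|A_{a|n}z|\leq2^{-\epsilon n}\|A_{a|n}\|\}\to0
\]
for each $\epsilon>0$. By (b) there is therefore a $c_1>0$ such that $\alpha_2(w)/|A_wz|\leq2^{-c_1n}$ for all words $w$ of length $n$ outside a set of $\PP$-measure $o(1)$, uniformly over unit vectors $z$. This ratio is never larger than $2^{Ln}$, where $L\geq1$ is such that $\|A_i^{-1}\|\leq2^L$ for all $i$.

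For $0<t\leq s$ the sequence
\[
S_n(t):=\sup_{|z|=1}\sum_{|w|=n}\alpha_1(w)^s\Big(\frac{\alpha_2(w)}{|A_wz|}\Big)^t
\]
is submultiplicative, since each term equals $\alpha_1(w)^{s-t}(\alpha_1(w)\alpha_2(w))^t|A_wz|^{-t}$. For fixed $R$ we have $\limsup_nS_n(R/n)\leq C2^{-c_1R}$, with $C$ independent of $R$. So $S_n(t)<1$ for some $n$ and $t$, and for this $t$ the sequence decays exponentially.

By Markov's inequality, (\ref{Gibbs}) and Lemma \ref{Compare}, there are $c_2,c_3>0$ such that the word $w=a|n$ satisfies
\[
|A_wz|\geq2^{2c_2n}\alpha_2(w)\qquad\text{and}\qquad r_w(\theta)\geq2^{-c_2n}\alpha_1(w)
\]
outside a set of $\PP_\theta$-measure $\lesssim2^{-c_3n}$. For such a word, choose unit vectors $g,g'$ with $A_wg=\alpha_1(w)g'$. Then $A_wv$ differs from $\alpha_1(w)\ip{g}{v}g'$ by at most $\alpha_2(w)|v|$. When $n$ is large it follows that $\alpha_1(w)|\ip{g}{z}|\geq2^{2c_2n-1}\alpha_2(w)$ and $|\ip{\theta}{g'}|\geq2^{-c_2n-1}$. Hence $|\ip{\theta}{A_wz}|\geq\alpha_2(w)$, and so
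\[
|\ip{\theta_w}{z}|\geq\frac{\alpha_2(w)}{\alpha_1(w)}>2^{-Ln}.
\]
Applying this to the last $n$ letters of a word of length $N\geq n$, and using the Markov property, we get $\PP_\theta\{a:|\ip{\theta_{a|N}}{z}|\leq2^{-Ln}\}\lesssim2^{-c_3n}$. This gives (c), after decreasing $\gamma$ if necessary.
\end{proof}

\end{document}
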